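# The Helffer–Nier conjecture is false, but true for polynomials bounded below

Claude

*Autonomous unpublished manuscript*

**Abstract.** Helffer and Nier conjectured in 2005 that the Kramers–Fokker–Planck operator has compact resolvent if and only if the associated Witten Laplacian does. We disprove this in every dimension, and with a polynomial potential in every dimension $d\ge2$. We then prove the conjecture, with explicit criteria, for all polynomials bounded below, for all convex potentials, and whenever $|\nabla^2V|\le\varepsilon|\nabla V|^2+C_\varepsilon$ for every $\varepsilon>0$. In the last condition, "every" cannot be replaced by "some" when $d\ge2$. We also show that a Poincaré inequality does not imply exponential $L^2$ relaxation of the kinetic equation in general, but does for every polynomial potential.

## 1. Introduction

Throughout, $V\in C^\infty(\mathbb R^d;\mathbb R)$ and $\langle z\rangle=(1+|z|^2)^{1/2}$. The Kramers–Fokker–Planck operator on $L^2(\mathbb R^{2d}_{x,v})$ is
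$$K=X+O,\qquad X=v\cdot\nabla_x-\nabla V(x)\cdot\nabla_v,\qquad O=-\Delta_v+\tfrac14|v|^2-\tfrac d2 .$$
The Witten Laplacian on $L^2(\mathbb R^d)$ is
$$\Delta_V=-\Delta+\tfrac14|\nabla V|^2-\tfrac12\Delta V .$$
Both are defined by closure from $C_c^\infty$. Then $\Delta_V$ is self-adjoint, and $K$ is maximal accretive [HN, Prop. 5.5].

**Conjecture** (Helffer–Nier [HN, Conjecture 1.2]). *$K$ has compact resolvent if and only if $\Delta_V$ has compact resolvent.*

### Previous results

Helffer and Nier proved the "only if" part. Compactness of the resolvent of $K$ has been established under the following additional hypotheses.

* Hérau–Nier [HeN] and Helffer–Nier [HN] treated potentials satisfying symbol-type estimates.
* Li [L1] proved the conjecture when $|\nabla^2V|\le C\langle\nabla V\rangle^s$ with $s<4/3$.
* Li [L2] gave criteria involving one-sided Hessian bounds. One of them requires $\nabla^2V\le C\langle\nabla V\rangle^{4/3}I$ and $|\nabla V|\to\infty$.
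* Ben Said–Nier–Viola [BNV] treated polynomials of degree at most two. Ben Said treated a class of polynomials with quadratic limiting behaviour [B1] and a class of homogeneous potentials [B2].

See [ABL] for a recent discussion. To my knowledge the conjecture has remained open, even for polynomials bounded below.

The conjecture is motivated by the return to equilibrium. Put $H=\frac12|v|^2+V$ and $d\mu=e^{-V}dx$. If $\mu$ is finite, let $\Pi$ be the orthogonal projection onto $\mathbb Ce^{-H/2}$. We say that $K$ *relaxes exponentially* if $\|e^{-tK}-\Pi\|\le Ce^{-ct}$ for some $C,c>0$.

Exponential relaxation is known to follow from a Poincaré inequality for $\mu$ together with a Hessian condition, such as $|\nabla^2V|\le C\langle\nabla V\rangle$ [V, DMS] or $\nabla^2V\ge-CI$ [FLL]. Convergence in weighted norms has been proved for confining potentials satisfying condition (H) below [HM, CHSG].

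### New results

**Theorem 1.** *In each of the following cases, $\Delta_V$ has compact resolvent and $K$ does not.*

(a) *$d\ge1$ and $V=|x|^2+2\sin(x_1^2)$.*

(b) *$d\ge2$ and $V=x_1^2x_2^2+x_1^3x_2^3+\sum_{j\ge3}x_j^2$.*

(c) *$d\ge2$ and a suitable $V\ge\frac12|x|^2-C$ with $|\nabla V|\to\infty$ and $|\nabla^2V|\le C\langle\nabla V\rangle^2$.*

(d) *$d\ge1$ and a suitable $V$ with $V/|x|^2\to1$, for which moreover $\|e^{-tK}-\Pi\|=1$ for all $t\ge0$.*

In (d), $\mu$ satisfies a Poincaré inequality, since $\Delta_V$ has discrete spectrum and a one-dimensional kernel.

A function is *semialgebraic* if its graph is a semialgebraic set. Every polynomial is semialgebraic.

**Theorem 2.** *The conjecture holds in the following two cases.*

(a) *Let $V$ be convex, or semialgebraic with $V\ge-C\langle x\rangle$. Then*
$$K\text{ has compact resolvent}\iff\Delta_V\text{ has compact resolvent}\iff\lim_{|x|\to\infty}\frac{V(x)}{|x|}=+\infty .$$

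(b) *Suppose that for every $\varepsilon>0$ there is $C_\varepsilon$ with*
$$|\nabla^2V|\le\varepsilon|\nabla V|^2+C_\varepsilon .\tag{H}$$
*Then*
$$K\text{ has compact resolvent}\iff\Delta_V\text{ has compact resolvent}\iff\lim_{|x|\to\infty}|\nabla V(x)|=\infty .$$

Part (a) needs no nondegeneracy assumption. It covers every polynomial bounded below and, by Lemma 9, every polynomial with $e^{-V}\in L^1$. Part (b) extends Li's range $s<4/3$ to $s<2$. Theorem 1(c) shows that this range is optimal for $d\ge2$.

**Theorem 3.** *Let $V$ be semialgebraic or convex, with $e^{-V}\in L^1$. The following are equivalent:*

1. *$K$ relaxes exponentially;*
2. *$\mu$ satisfies a Poincaré inequality;*
3. *$\liminf_{|x|\to\infty}V(x)/|x|>0$.*

The convex case of Theorem 3 is essentially known; the semialgebraic case is the new one. Both semialgebraic results rest on the following substitute for Euler's identity for homogeneous functions.

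**Theorem 4.** *Let $V$ be semialgebraic, with $V(x)\to+\infty$ as $|x|\to\infty$. There is a globally Lipschitz vector field $Z$ on $\mathbb R^d$ such that $Z\cdot\nabla V\ge V$ outside a compact set.*

We do not classify all smooth potentials, or all polynomials unbounded below, for which $K$ has compact resolvent.

### Method and credits

The Witten form is also central to the analysis of principal eigenvalues at small diffusion by Peng, Zhang and Zhou [PZZ, §2], which follows Chen and Lou [CL]. They conjugate a drift Laplacian to Witten form. They bound that form from below one direction at a time, and by integrating against a Lipschitz vector field. They then match these bounds with test functions concentrating at critical points.

Our counterexamples also use concentrating test functions, but on phase space. In a well of width $\ell$ and fixed depth, the Witten form is of order $\ell^{-2}$. A function of the energy localized in the same well is annihilated by $X$, so $K$ acts on it with size $O(1)$. Physically, this is the difference between Kramers' high-friction and low-friction escape rates [Kr].

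For the positive results we use bounded multipliers, as Li does in [L2] following an idea of Lerner. We build them from auxiliary vector fields like those in the Lyapunov functions of Wu [W] and Herzog–Mattingly [HM]. Theorem 4 produces such a field by combining semialgebraic curve selection with the finiteness principle of Fefferman and Shvartsman [FS].

## 2. Preliminaries

**The Witten form.** For $g=fe^{-V/2}$,
$$q(g):=\langle\Delta_Vg,g\rangle=\int\big|\nabla g+\tfrac12g\nabla V\big|^2dx=\int|\nabla f|^2d\mu .$$
Thus $\Delta_V$ has compact resolvent if and only if
$$\mathcal B_V=\Big\{f\in C_c^\infty:\int(|f|^2+|\nabla f|^2)\,d\mu\le1\Big\}$$
is relatively compact in $L^2(\mu)$. By Rellich's theorem this is equivalent to
$$\lim_{R\to\infty}\ \sup_{f\in\mathcal B_V}\int_{|x|>R}|f|^2d\mu=0.\tag{1}$$
Condition (1) holds for $V=c|x|^2$ with $c>0$. It is unaffected by adding a bounded smooth function to $V$, since the two weights are then comparable.

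**The easy implication.** For $f\in C_c^\infty(\mathbb R^d)$, a cutoff in $v$ shows that $fe^{-H/2}\in D(K)$, and
$$K(fe^{-H/2})=(v\cdot\nabla f)e^{-H/2},\qquad\|K(fe^{-H/2})\|^2=(2\pi)^{d/2}\int|\nabla f|^2d\mu .\tag{2}$$
Hence, if $K$ has compact resolvent, so does $\Delta_V$.

If $\mu$ is finite, letting $f\to1$ in (2) gives $Ke^{-H/2}=0$. Integration by parts gives $\Pi K=0$. Therefore $e^{-tK}\Pi=\Pi e^{-tK}=\Pi$.

**Energy estimates.** Put $b=\nabla_v+v/2$, so that $O=b^*\cdot b$. For $u\in C_c^\infty(\mathbb R^{2d})$ and $\tau\in\mathbb R$,
$$\|bu\|^2=\operatorname{Re}\langle(K-i\tau)u,u\rangle\le\|(K-i\tau)u\|\,\|u\|.\tag{3}$$
For each fixed $x$,
$$\int\big(|\nabla_vu|^2+\tfrac14|v|^2|u|^2\big)\,dv=\int\big(|bu|^2+\tfrac d2|u|^2\big)\,dv.\tag{4}$$

## 3. Proof of Theorem 1

In each case we construct nonzero $u_n\in D(K)$ whose supports escape to infinity in $x$, and which satisfy
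$$\|Ku_n\|\le C\|u_n\|.\tag{5}$$
The normalized sequence is bounded in graph norm and tends weakly to zero. Hence $K$ cannot have compact resolvent.

It suffices to treat the smallest dimension in each case. Indeed, let $V=V_1(x')+|x''|^2$. Then $\Delta_V$ is the tensor sum of $\Delta_{V_1}$ and a harmonic oscillator, so it has compact resolvent if $\Delta_{V_1}$ does. Also, for $m=e^{-|x''|^2/2-|v''|^2/4}$ we have $K_V(u\otimes m)=(K_{V_1}u)\otimes m$.

Parts (a) and (b) use the following observation. If $W\in C^\infty(\mathbb R)$ has a strict local minimum at $y_0$, there is a nonzero $\Phi\in C_c^\infty(\mathbb R^2_{y,p})$ with
$$p\,\Phi_y-W'(y)\,\Phi_p=0.\tag{6}$$
To see this, choose a compact interval $I$ around $y_0$ and a number $E$ with $W(y_0)<E<\min_{\partial I}W$. Take a smooth $\theta$ that vanishes on $[E,\infty)$ and has $\theta(W(y_0))=1$. Then $\Phi=\mathbf 1_I(y)\,\theta(\frac12p^2+W(y))$ has the required properties.

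### Part (a)

Let $d=1$. Since $V-x^2$ is bounded, $\Delta_V$ has compact resolvent.

Write $V(x)=W(x^2)$ with $W(y)=y+2\sin y$. This $W$ has a strict local minimum at $4\pi/3$. With $\Phi$ as in (6), set
$$u_n(x,v)=\Phi(x^2-2\pi n,v).$$
Since $W'$ is $2\pi$-periodic, $Xu_n=0$. Hence $Ku_n=(O\Phi)(x^2-2\pi n,v)$. Substituting $y=x^2-2\pi n$ gives, for large $n$,
$$\frac{\|Ku_n\|^2}{\|u_n\|^2}=\frac{\iint|O\Phi|^2(y+2\pi n)^{-1/2}\,dy\,dv}{\iint|\Phi|^2(y+2\pi n)^{-1/2}\,dy\,dv}\longrightarrow\frac{\|O\Phi\|^2}{\|\Phi\|^2}.$$
This proves (5).

### Part (b)

Let $d=2$, so that $V=W(x_1x_2)$ with $W(y)=y^2+y^3$.

*The Witten Laplacian.* The one-dimensional operator $\Delta_W$ is nonnegative. Its spectrum is discrete, because $\frac14W'^2-\frac12W''\to+\infty$. An element of its kernel is a multiple of $e^{-W/2}$, and this function is not in $L^2(\mathbb R)$. So there is $\lambda>0$ with
$$\int|h'+\tfrac12W'h|^2dy\ge\lambda\int|h|^2dy,\qquad h\in C_c^\infty(\mathbb R).$$
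Let $g\in C_c^\infty(\mathbb R^2)$. For fixed $x_2\ne0$, the substitution $y=x_1x_2$ gives
$$\int|\partial_1g+\tfrac12g\,\partial_1V|^2dx_1\ge\lambda x_2^2\int|g|^2dx_1 .$$
The same holds with the two variables exchanged. Integrating and adding,
$$q(g)\ge\lambda\int|x|^2|g|^2dx .$$
This implies (1).

*The kinetic operator.* The function $W$ has a strict local minimum at $0$. Take $\Phi$ as in (6) and a nonzero $\psi\in C_c^\infty(\mathbb R^2)$. Set
$$u_n=\Phi(x_1x_2,v_1)\,\psi(x_2-n,v_2).$$
Then, with $W'$ evaluated at $x_1x_2$,
$$Xu_n=x_2\,(v_1\Phi_y-W'\Phi_p)\,\psi+x_1v_2\,\Phi_y\,\psi+v_2\,\Phi\,\partial_1\psi-x_1W'\,\Phi\,\partial_2\psi .$$
The first term vanishes by (6). On the support of $u_n$ we have $x_2=n+O(1)$, $x_1=O(1/n)$ and $v=O(1)$. So the other three terms and $Ou_n$ are bounded uniformly in $n$, and the support has measure $O(1/n)$. Thus $\|Ku_n\|^2\le C/n$.

The substitution $y=x_1x_2$ gives $n\|u_n\|^2\to\|\Phi\|^2\|\psi\|^2>0$. This proves (5).

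### Part (c)

Let $d=2$. Since $|\nabla V|\to\infty$ excludes distant wells, we trap the particle near a periodic orbit instead.

Let $Q(y)=\frac12y_1^2+2y_2^2$. Every solution of $\ddot y=-\nabla Q(y)$ is $2\pi$-periodic. The solution $(\cos t,\cos2t)$ traces the arc
$$\Gamma=\{(s,2s^2-1):|s|\le1\}.$$

*Step 1. There is $W\in C^\infty(\mathbb R^2)$ without critical points, equal to $Q$ near $\Gamma$ and to $y_2$ outside a compact set.*

Use the global coordinates $s=y_1$, $r=2y_1^2-1-y_2$. On $r=0$,
$$Q_s=s(32s^2-15),\qquad Q_r=4-8s^2 .$$
At the zeros of $Q_s$, the derivative $Q_r$ equals $4$ or $1/4$. By compactness, $Q_r+AQ_s^2>0$ on $\Gamma$ for some large $A$.

Put $P=s-Ar\,Q_s(s,0)$. Along $\Gamma$ we have $P=s$ and
$$P_sQ_r-P_rQ_s=Q_r+AQ_s^2>0 .$$
So $(P,Q)$ is injective on $\Gamma$ and is a local diffeomorphism along $\Gamma$. It therefore embeds a neighbourhood of $\Gamma$. That neighbourhood contains a smooth closed disc $D$ with $\Gamma$ in its interior, for instance a thin ellipse in the coordinates $(s,r)$. Replacing $P$ by $-P$ if necessary, we may assume that $y\mapsto(P,Q)$ preserves orientation on $D$.

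By the disc theorem [Hi, Ch. 8, Thm. 3.1], any two orientation-preserving embeddings of a closed disc in $\mathbb R^2$ differ by a compactly supported diffeomorphism. Hence $(P,Q)|_D$ extends to a diffeomorphism of $\mathbb R^2$ that is the identity outside a compact set. Let $W$ be its second component. Then $W$ has the stated properties. In particular $\inf|\nabla W|>0$ and $\nabla^2W$ is bounded.

*Step 2. A first integral.* Take a nonnegative bump function supported close to one phase point of the orbit above. Average it over one period of the Hamiltonian flow of $\frac12|v|^2+Q$. This gives a nonzero $\Phi\in C_c^\infty(\operatorname{int}D\times\mathbb R^2)$ with
$$v\cdot\nabla_y\Phi-\nabla W\cdot\nabla_v\Phi=0 .$$

*Step 3. The potential.* Choose an open ball $B_L$ containing $D$ and $\operatorname{supp}(W-y_2)$. Choose $\chi\in C_c^\infty(B_L)$ with $\chi=1$ on $D$. Let $a_n=(0,n)$, and note that
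$$\tfrac12|a_n+y/n|^2=\tfrac12n^2+y_2+\frac{|y|^2}{2n^2}.$$
For $n\ge n_0$ with $n_0$ large, the balls $B(a_n,L/n)$ are disjoint. Define $V=\frac12|x|^2$ outside these balls, and
$$V(a_n+y/n)=\tfrac12n^2+W(y)+(1-\chi(y))\frac{|y|^2}{2n^2},\qquad|y|<L .$$
Then $V$ is smooth and $V-\frac12|x|^2$ is bounded. So $\Delta_V$ has compact resolvent.

If $n_0$ is large enough, then $|\nabla V|\ge cn$ and $|\nabla^2V|\le Cn^2$ on the $n$-th ball. This gives the bounds stated in (c).

Finally, $u_n=\Phi(n(x-a_n),v)$ satisfies $Xu_n=0$. Hence $\|Ku_n\|/\|u_n\|=\|O\Phi\|/\|\Phi\|$, which proves (5).

### Part (d)

Let $d=1$. Choose $\phi\in C_c^\infty((-1,1);[0,1])$ with $\phi=1$ on $[-\frac12,\frac12]$. Put $\ell_n=e^{-2n}$, $I_n=[n-\ell_n,n+\ell_n]$ and
$$V(x)=x^2-\sum_{n\ge5}n\,\phi\Big(\frac{x-n}{\ell_n}\Big).$$

*The Witten Laplacian.* Let $f\in\mathcal B_V$ and $g=fe^{-x^2/2}$. Since $e^{-V}\ge e^{-x^2}$, we have $\|g\|\le1$ and
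$$\int(|g'|^2+x^2|g|^2)\,dx=\int(|f'|^2+|f|^2)e^{-x^2}dx\le1 .$$
In particular $\|g\|_\infty^2\le\|g\|\,\|g'\|\le1$. Therefore
$$\int_{|x|>R}|f|^2d\mu\le R^{-2}+\sum_{n>R-1}2\ell_ne^n ,$$
and (1) holds.

*The kinetic operator.* Choose a smooth $\theta$ equal to $1$ on $(-\infty,-3]$ and to $0$ on $[-2,\infty)$. Put $h=H-n^2$ and
$$u_n=\mathbf 1_{I_n}(x)\,\theta(h)\,e^{-h/2}.$$
On $I_n$ we have $|x^2-n^2|\le1$, so $h\ge-1$ near the endpoints of $I_n$. Thus $u_n\in C_c^\infty$ and $Xu_n=0$. On $I_n\times\mathbb R$, a direct computation gives
$$Ku_n=\big((v^2-1)\theta'(h)-v^2\theta''(h)\big)e^{-h/2}.$$
On the support of this function, $-3\le h\le-2$ and $v^2\le2n$. Hence $\|Ku_n\|^2\le C\ell_nn^{5/2}$.

For $|x-n|\le\ell_n/2$ and $|v|\le1$ we have $h\le\frac32-n\le-3$. Hence $\|u_n\|^2\ge c\,\ell_ne^n$.

So $\hat u_n=u_n/\|u_n\|$ satisfies $\|K\hat u_n\|\to0$, which proves (5). Moreover
$$\|e^{-tK}\hat u_n-\hat u_n\|\le t\|K\hat u_n\|\to0,$$
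and $\Pi\hat u_n\to0$ by weak convergence. Thus $\|e^{-tK}-\Pi\|\ge1$. The reverse inequality follows from $e^{-tK}-\Pi=e^{-tK}(1-\Pi)$. ∎

## 4. Escape fields

Let $\Lambda,\delta>0$. A *$(\Lambda,\delta)$-field* is a locally Lipschitz vector field $Y$ on some exterior region $\{|x|>R\}$ such that
$$|Y|\le1,\qquad|DY|\le\delta\ \text{ a.e.},\qquad Y\cdot\nabla V\ge\Lambda .$$
Here $|DY|$ is the operator norm.

**Proposition 5.**

(a) *If a $(\Lambda,1)$-field exists for every $\Lambda$, then $K$ has compact resolvent.*

(b) *Suppose that $\mu$ is finite and that, for some fixed $\Lambda>0$, a $(\Lambda,\delta)$-field exists for every $\delta>0$. Then $K$ relaxes exponentially.*

The proof uses one estimate at infinity and one local estimate.

**Lemma 6.** *Let $Y$ be a $(\Lambda,\delta)$-field on $\{|x|>R\}$. Let $u\in C_c^\infty(\{|x|>R\}\times\mathbb R^d)$ with $\|u\|=1$. Let $\tau\in\mathbb R$ and $\eta=\|(K-i\tau)u\|$. Then*
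$$\frac{\Lambda}{1+2d+4\eta}\le\delta(2d+4\eta)+2\pi\eta+2\sqrt\eta .\tag{7}$$

*Proof.* By (3) and (4), $\|bu\|^2\le\eta$ and $\||v|u\|^2\le2d+4\eta$. Put
$$a=\arctan(Y\cdot v),\qquad w=\frac1{1+(Y\cdot v)^2}.$$
Then $|a|\le\pi/2$, $\nabla_va=wY$, and $Xa=w\,(v\cdot DYv-Y\cdot\nabla V)$ almost everywhere.

Since $a$ is locally Lipschitz and $X$ is divergence free, integration by parts gives
$$2\operatorname{Re}\langle Xu,au\rangle=-\int(Xa)|u|^2,\qquad\operatorname{Re}\langle Ou,au\rangle=\int a|bu|^2+\operatorname{Re}\int w\,\bar u\,Y\cdot bu .$$
Also $\operatorname{Re}\langle i\tau u,au\rangle=0$. Therefore
$$\int w\,(Y\cdot\nabla V)|u|^2=\int w\,(v\cdot DYv)|u|^2+2\operatorname{Re}\langle(K-i\tau)u,au\rangle-2\int a|bu|^2-2\operatorname{Re}\int w\,\bar u\,Y\cdot bu .$$
The four terms on the right are at most $\delta(2d+4\eta)$, $\pi\eta$, $\pi\eta$ and $2\sqrt\eta$ respectively.

The left side is at least $\Lambda\int w|u|^2$. By Cauchy–Schwarz,
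$$1\le\int w|u|^2\int w^{-1}|u|^2\le(1+2d+4\eta)\int w|u|^2 .$$
This proves (7). ∎

**Lemma 7.** *Let $\mathcal U$ be the set of $u\in C_c^\infty(\mathbb R^{2d})$ such that $\|u\|\le1$ and $\|(K-i\tau)u\|\le1$ for some $\tau\in\mathbb R$. For every $R$, the set $\mathcal U$ is relatively compact in $L^2(\{|x|<R\}\times\mathbb R^d)$.*

*Proof.* The fields $\partial_{v_j}$, $\partial_t+X$ and $[\partial_{v_j},\partial_t+X]=\partial_{x_j}$ span $\mathbb R^{1+2d}$. By Hörmander's subelliptic estimate [Hö], for each compact subset of $\mathbb R^{1+2d}$ there are $\sigma,C>0$ such that
$$\|U\|_{H^\sigma}\le C\big(\|(\partial_t+K)U\|+\|U\|\big)$$
for all smooth $U$ supported in that set.

Apply this to $U=\varphi(t)e^{-i\tau t}\zeta(x,v)u$, where $\varphi\ne0$ and $\zeta$ are fixed test functions. We have
$$(\partial_t+K)U=e^{-i\tau t}\big(\varphi'\zeta u+\varphi\zeta(K-i\tau)u+\varphi[K,\zeta]u\big),$$
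$$[K,\zeta]u=(X\zeta-\Delta_v\zeta)u-2\nabla_v\zeta\cdot\nabla_vu .$$
By (3) and (4), these are bounded in $L^2$, uniformly in $u$ and $\tau$. Since $\|U\|_{H^\sigma}\ge\|\varphi\|\,\|\zeta u\|_{H^\sigma}$, the set $\zeta\,\mathcal U$ is bounded in $H^\sigma$. It is therefore relatively compact in $L^2$. The uniform bound on $\||v|u\|$ from (4) controls the tails in $v$. ∎

*Proof of Proposition 5.* Given $R$, let $\chi=\chi(x)$ be smooth with $0\le\chi\le1$ and $|\nabla\chi|\le1$, equal to $0$ for $|x|\le R+1$ and to $1$ for $|x|\ge R+3$. Then
$$(K-i\tau)(\chi u)=\chi(K-i\tau)u+(v\cdot\nabla\chi)u.\tag{8}$$

(a) Fix $A>0$. For $\delta=1$ and $\Lambda$ large, (7) forces $\eta\ge A$. So there is $R$ such that $\|Ku\|\ge A\|u\|$ for all test functions $u$ supported in $\{|x|>R\}$.

Now let $u\in C_c^\infty$ satisfy $\|u\|\le1$ and $\|Ku\|\le1$. By (8), (3) and (4),
$$A\|\chi u\|\le1+\sqrt{2d+4}.$$
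Since $A$ is arbitrary, such functions have uniformly small tails in $x$. By Lemma 7 they form a relatively compact subset of $L^2$. As $C_c^\infty$ is a core, $K$ has compact resolvent.

(b) Choose $\delta$ with $2d\delta<\Lambda/(1+2d)$. Then (7) fails for small $\eta$. So there are $c_0,R>0$ with
$$\|(K-i\tau)u\|\ge c_0\|u\|\tag{9}$$
for all $\tau\in\mathbb R$ and all test functions $u$ supported in $\{|x|>R\}$.

We claim that for some $c>0$,
$$\|(K-i\tau)u\|\ge c\|u\|\qquad\text{for all }\tau\in\mathbb R,\ u\in D(K)\cap\ker\Pi .\tag{10}$$
If not, the core property gives $u_n\in C_c^\infty$ and $\tau_n\in\mathbb R$ with
$$\|u_n\|=1,\qquad\Pi u_n\to0,\qquad(K-i\tau_n)u_n\to0 .$$
Pass to a subsequence with $u_n\rightharpoonup u$. By (3), $bu_n\to0$. Hence $bu=0$, that is, $u=f(x)e^{-H/2}$ with $f\in L^2(\mu)$. After passing to a further subsequence, there are two cases.

* If $|\tau_n|\to\infty$, then $u=0$, because $\tau_nu_n$ is bounded in the sense of distributions.
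* If $\tau_n\to\tau$, then $v\cdot\nabla f=i\tau f$ in the sense of distributions. Differentiating in $v$ gives $\nabla f=0$. Since $\Pi u=0$, again $u=0$.

By Lemma 7, $u_n\to0$ strongly on $\{|x|<R+3\}\times\mathbb R^d$. Integrating (4) over $|x|<R+3$ then gives $(v\cdot\nabla\chi)u_n\to0$. So $\|\chi u_n\|\to1$, while $(K-i\tau_n)(\chi u_n)\to0$ by (8). This contradicts (9) and proves (10).

Let $K_0$ be the restriction of $K$ to the invariant subspace $\ker\Pi$. Its spectrum lies in $\{\operatorname{Re}z\ge0\}$. A spectral point on $i\mathbb R$ would be a boundary point of the spectrum, hence an approximate eigenvalue, and (10) excludes this. So $i\mathbb R$ lies in the resolvent set of $K_0$, and the resolvent has norm at most $1/c$ there.

The Gearhart–Prüss theorem [P] states that a bounded $C_0$-semigroup on a Hilbert space decays exponentially if the resolvent of its generator exists and is uniformly bounded on $i\mathbb R$. Applying it to $e^{-tK_0}$ proves (b). ∎

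## 5. Proof of Theorem 4

We use the following theorem.

**Finiteness principle** (Fefferman–Shvartsman [FS, Theorem 1.1]). *Let $M$ be a metric space and $\lambda>0$. For each $x\in M$, let $F(x)\subset\mathbb R^d$ be nonempty, compact and convex. Suppose that the restriction of $F$ to every subset of at most $2^d$ points has a $\lambda$-Lipschitz selection. Then $F$ has a $\gamma\lambda$-Lipschitz selection on $M$, where $\gamma$ depends only on $d$.*

We also use three standard facts of semialgebraic geometry [BCR, vdD].

* **Tarski–Seidenberg.** A set defined from semialgebraic sets by a first-order formula is semialgebraic. In particular, $\nabla V$ is semialgebraic.
* **Semialgebraic choice.** A semialgebraic family of nonempty sets has a semialgebraic section.
* **Puiseux expansion.** A semialgebraic function $f$ on $[1,\infty)$ is $C^1$ for large $t$. Either it vanishes for all large $t$, or $f(t)\sim c\,t^\alpha$ and $tf'(t)/f(t)\to\alpha$ for some $c\ne0$ and $\alpha\in\mathbb Q$.

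By the last fact, $|tf'|\le C|f|$ for large $t$. If $f\to+\infty$, then $\alpha>0$, so also $tf'\ge\frac\alpha2f$ for large $t$.

Let $k=2^d$. For $t\ge1$, call a tuple $(p_1,\dots,p_k)\in(\mathbb R^d)^k$ *$t$-good* if there are $z_1,\dots,z_k\in\mathbb R^d$ such that, for all $i,j$,
$$|z_i|\le t|p_i|,\qquad|z_i-z_j|\le t|p_i-p_j|,\qquad z_i\cdot\nabla V(p_i)\ge V(p_i).\tag{11}$$
Repeated points are allowed.

**Claim.** *There is $t_0\ge1$ such that every tuple with $\min_i|p_i|\ge t_0$ is $t_0$-good.*

Suppose not. Then for every $t\ge1$ the set
$$S_t=\{(p_1,\dots,p_k):\ \min_i|p_i|\ge t\ \text{ and the tuple is not $t$-good}\}$$
is nonempty. The family $(S_t)$ is semialgebraic by Tarski–Seidenberg. Choose a semialgebraic section $t\mapsto(p_1(t),\dots,p_k(t))\in S_t$.

Since $|p_i(t)|\ge t$, we have $V(p_i(t))\to+\infty$. Apply the Puiseux estimates to the coordinates of $p_i$, to the coordinates of $p_i-p_j$, and to $V\circ p_i$. These are finitely many functions. So there are $c,C>0$ such that, for all large $t$ and all $i,j$,
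$$|tp_i'|\le C|p_i|,\qquad|tp_i'-tp_j'|\le C|p_i-p_j|,\qquad tp_i'\cdot\nabla V(p_i)\ge c\,V(p_i).$$
Then $z_i=tp_i'(t)/c$ satisfies (11) for all large $t\ge C/c$. This contradicts the definition of $S_t$ and proves the claim.

On $M=\{|x|\ge t_0\}$, with the Euclidean distance, define
$$F(x)=\{z\in\mathbb R^d:\ |z|\le t_0|x|,\ \ z\cdot\nabla V(x)\ge V(x)\}.$$
These sets are compact and convex. By the claim they are nonempty, and $F$ has a $t_0$-Lipschitz selection on every subset of at most $2^d$ points. The finiteness principle gives a Lipschitz selection $Z$ on $M$. Extend each coordinate of $Z$ to a Lipschitz function on $\mathbb R^d$. ∎

## 6. Proofs of Theorems 2 and 3

**Lemma 8.** *If $V\ge-C\langle x\rangle$ and $\Delta_V$ has compact resolvent, then $\int e^{a|x|}d\mu<\infty$ for every $a>0$.*

*Proof.* Let $m_k=\mu(\{k\le|x|<k+1\})>0$. The lower bound on $V$ gives $m_k\le C_1B^k$ for some $C_1$ and some $B>1$. Fix $A>B$.

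There is $R$ such that
$$\int|\nabla f|^2d\mu\ge2A\int|f|^2d\mu$$
for all Lipschitz $f$ with compact support in $\{|x|>R\}$. Otherwise there would be a normalized, weakly null sequence bounded in form norm, contradicting compactness.

Take $f(x)=\big(1-\operatorname{dist}(|x|,[k,k+1])\big)_+$. This gives, for some $k_0$,
$$m_{k-1}+m_{k+1}\ge2A\,m_k\qquad(k\ge k_0).$$
Suppose $m_{k-1}\le Am_k$ for some $k\ge k_0$. Then $m_{k+1}\ge Am_k$, and in particular $m_k\le Am_{k+1}$. By induction $m_{k+j}\ge A^jm_k$ for all $j$. This contradicts $A>B$.

Hence $m_k<m_{k-1}/A$ for all $k\ge k_0$. Since $A$ can be taken arbitrarily large, the lemma follows. ∎

**Lemma 9.** *Let $V$ be semialgebraic or convex, and let $a\ge0$. If $\int e^{a|x|}d\mu<\infty$, then $\liminf_{|x|\to\infty}V(x)/|x|\ge a$.*

*Proof.* If $V$ is semialgebraic, then $|\nabla V|\le C\langle x\rangle^N$ for some $N\ge0$, because continuous semialgebraic functions on $\mathbb R^d$ have polynomial growth. So $V\le V(x)+C$ on the ball $B(x,\langle x\rangle^{-N})$. Integrating over this ball gives
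$$V(x)\ge a|x|-Nd\log\langle x\rangle-C .$$

If $V$ is convex, then $V\le\frac12V(x)+\frac12\max_{|y|\le1}V(y)$ on $B(x/2,1/2)$. Integrating over this ball gives $V(x)\ge a|x|-C$. ∎

**Lemma 10.** *Let $V$ be semialgebraic or convex, with $V\to+\infty$. There are $A>0$ and a locally Lipschitz field $Y$ such that, for large $|x|$,*
$$|Y|\le1,\qquad|DY|\le\frac2{|x|}\ \text{ a.e.},\qquad Y\cdot\nabla V\ge\frac{V(x)}{A|x|}.$$

*Proof.* There is a Lipschitz field $Z$ with $Z\cdot\nabla V\ge V$ for large $|x|$. In the semialgebraic case this is Theorem 4. In the convex case take $Z=2x$, and use $x\cdot\nabla V\ge V(x)-V(0)$.

Choose $A$ with $\operatorname{Lip}Z\le A$ and $|Z(x)|\le A|x|$ for $|x|\ge1$. Then $Y=Z/(A|x|)$ has the stated properties. ∎

**Proof of Theorem 2(a).** A convex function lies above an affine function, so $V\ge-C\langle x\rangle$ in both cases.

If $K$ has compact resolvent, so does $\Delta_V$, by (2). If $\Delta_V$ has compact resolvent, Lemmas 8 and 9 give $V/|x|\to+\infty$. If $V/|x|\to+\infty$, Lemma 10 gives a $(\Lambda,1)$-field for every $\Lambda$. Then $K$ has compact resolvent by Proposition 5(a). ∎

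**Proof of Theorem 2(b).** If $K$ has compact resolvent, so does $\Delta_V$, by (2).

Suppose that $|\nabla V(x_n)|$ stays bounded along a sequence with $|x_n|\to\infty$. By (H), the function $\langle\nabla V\rangle^{-1}$ is globally Lipschitz. So $|\nabla V|$ is uniformly bounded on the balls $B(x_n,r)$, for some fixed $r>0$. For a nonzero $g\in C_c^\infty(B(0,r))$, the values $q(g(\cdot-x_n))$ are then bounded. Hence $\Delta_V$ does not have compact resolvent.

Finally, suppose $|\nabla V|\to\infty$. Given $\Lambda$, put $Y=\Lambda\nabla V/|\nabla V|^2$ for large $|x|$. Then $Y\cdot\nabla V=\Lambda$ and $|Y|\to0$. By (H),
$$|DY|\le3\Lambda\frac{|\nabla^2V|}{|\nabla V|^2}\to0 .$$
So Proposition 5(a) applies, and $K$ has compact resolvent. ∎

**Proof of Theorem 3.**

$1\Rightarrow2$. For $u\in D(K)$, using $\Pi Ku=0$,
$$u-\Pi u=\int_0^\infty(e^{-tK}-\Pi)Ku\,dt .$$
So $\|u-\Pi u\|\le C\|Ku\|$. For $u=fe^{-H/2}$ this is the Poincaré inequality for $\mu$, by (2).

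$2\Rightarrow3$. We recall the classical Gromov–Milman argument. Since $\mu$ is finite, the Poincaré inequality extends to bounded Lipschitz functions. Apply it to $f=\min\{1,(|x|-k)_+\}$, and write $T_k=\mu(\{|x|\ge k\})$. Once $T_k\le\frac12\mu(\mathbb R^d)$, we obtain
$$T_{k+1}\le C(T_k-T_{k+1}).$$
So $T_k$ decays geometrically, and $\int e^{a|x|}d\mu<\infty$ for some $a>0$. Lemma 9 gives statement 3.

$3\Rightarrow1$. By Lemma 10 there is $\Lambda>0$ such that a $(\Lambda,\delta)$-field exists for every $\delta>0$. Apply Proposition 5(b). ∎
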